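\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Spec}{\mathscr S}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Quad}{\mathcal Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{The Fourier Weights of Critical Percolation, Level by Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

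\begin{abstract}
Let $W_k$ be the Fourier weight at level $k$ of the crossing of a quad of size $R$, in critical site percolation on the triangular grid. We prove that $W_k=O(k^{-1/3}R^{-1/2})$ for every $k$. For $1\ll k\ll R^{3/4}$, the weight is asymptotic to a constant times $k^{-1/3}R^{-1/2}$ if $k$ is odd, and is of smaller order if $k$ is even. For $k$ of order $R^{3/4}$ we obtain a local limit theorem. The quad may be any Jordan domain. Summation over levels turns the lower tail estimate of Garban, Pete and Schramm into an asymptotic formula, and extends it from rectangles to all quads.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Some general background}

A function of finitely many uniform bits $\om_x\in\{-1,1\}$ can be written as $f=\sum_S\widehat f(S)\chi_S$, where $\chi_S=\prod_{x\in S}\om_x$. When $|f|=1$, the numbers $\widehat f(S)^2$ are the probabilities of a random set $\Spec$, the \textbf{spectral sample}. The \textbf{weight at level} $k$ is
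\[
W_k:=\PP[|\Spec|=k]=\sum_{|S|=k}\widehat f(S)^2 .
\]
If every bit is resampled at rate $1$, then the values of $f$ at times $0$ and $t$ have covariance $\sum_{k\ge1}e^{-tk}W_k$.

Benjamini, Kalai and Schramm \cite{BKS} began the study of these weights for the crossing of an $R\times R$ square in critical percolation. On the triangular grid, Schramm and Steif \cite{SSt} showed that $W_k\le kR^{-1/4+o(1)}$. Garban, Pete and Schramm \cite[Theorem 1.1]{GPS} then found the order of the lower tail of $|\Spec|$, both on this grid and on $\mathbb Z^2$. With the arm asymptotics of Du, Gao, Li and Zhuang \cite{DGLZ}, their theorem on the triangular grid reads
\begin{equation}\label{e.gps}
W_1+\dots+W_k\asymp k^{2/3}R^{-1/2},\qquad 1\le k\le R^{3/4}.
\end{equation}
Tassion and Vanneuville \cite{TV} gave a proof without Fourier analysis, which also covers non-monotone arm events. Recently, Shmalo \cite{Sh} determined the order of the entropy of $\Spec$, and showed that its law is asymptotically singular to that of the pivotal set.

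These results leave three questions open. First, \eqref{e.gps} does not say how the weight is shared among the levels. As far as we know, the best bound for a single $W_k$ has been the right side of \eqref{e.gps}, which is $k$ times the average weight. Second, \eqref{e.gps} holds only up to constants. Third, it is proved for rectangles. For other quads, \cite[Theorem 7.4]{GPS} gives tightness without a rate, and the order of $\E|\Spec|$ and of the lower tail are Problems 6 and 7 in \cite[Section 11]{GPS}. We answer all three questions on the triangular grid.

\subsection{The main result}

We identify sites with hexagons. A \textbf{quad} is a Jordan domain whose boundary is divided into four sides: left, top, right and bottom. A \textbf{lattice quad} is a quad made of hexagons, such that each of its four corners is a vertex of exactly one of these hexagons. Its crossing function is $1$ if an open path joins the left and right sides, and $-1$ otherwise.

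Fix a quad $\Quad$, with no regularity assumption. Let $\Om_R$ be any lattice quads such that the sides of $R^{-1}\Om_R$ converge uniformly, up to parametrization, to those of $\Quad$. Let $f=f_R$ be the crossing function of $\Om_R$. Throughout, $R$ is large, and constants may depend on the family $(\Om_R)$ unless they are called absolute.

\begin{theorem}\label{t.main}
The weights of $f_R$ have the following properties.
\begin{enumerate}
\item[(i)] $W_k\le Ck^{-1/3}R^{-1/2}$ for every $k\ge1$.
\item[(ii)] There are $A(\Quad)\in(0,\infty)$ and a sequence $(w_k)$, independent of $\Quad$, such that
\[
R^{1/2}\,W_k=A(\Quad)\,w_k+o(k^{-1/3})
\]
whenever $R\to\infty$ and $1\le k=o(R^{3/4})$. We have $w_1=1$ and $w_k=0$ for even $k$. For an absolute constant $\kappa\in(0,\infty)$, we have $w_k\sim\kappa k^{-1/3}$ as $k\to\infty$ through odd values.
\item[(iii)] There are continuous functions $\varrho_0,\varrho_1$ on $(0,\infty)$, depending only on $\Quad$, such that for every $\eps>0$,
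\[
\lim_{R\to\infty}\ \sup_{k\ge\eps R^{3/4}}\bigl|R^{3/4}W_k-\varrho_{k\bmod2}(kR^{-3/4})\bigr|=0 .
\]
\end{enumerate}
\end{theorem}

Thus (i) gains the full factor $k$ over \eqref{e.gps}, and is sharp at all large odd levels $k=o(R^{3/4})$. The natural guess that $W_k\asymp k^{-1/3}R^{-1/2}$ at every level is false. The quad enters (ii) only through $A(\Quad)=\lim R^{1/2}\sum_x\PP[x\text{ is pivotal}]^2$.

\begin{corollary}\label{c.tail}
For every quad, $\E|\Spec|\asymp R^{3/4}$ and \eqref{e.gps} holds. Moreover,
\begin{align*}
\PP[0<|\Spec|\le k]&\sim\tfrac34\kappa A(\Quad)\,k^{2/3}R^{-1/2}&&\text{if }1\ll k\ll R^{3/4},\\
\operatorname{Cov}\bigl(f(\om_0),f(\om_t)\bigr)&\sim\tfrac12\Gamma(\tfrac23)\,\kappa A(\Quad)\,t^{-2/3}R^{-1/2}&&\text{if }R^{-3/4}\ll t\ll1,
\end{align*}
where $(\om_t)$ is dynamical percolation with resampling rate $1$.
\end{corollary}

We point out two limitations. Unlike \cite{GPS}, we do not treat $\mathbb Z^2$. Also, we discretize the quad, whereas \cite{GPS} uses continuous paths inside $R\Quad$. Our results hold for every discretization as above.

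\subsection{A rough outline of the proof}

As in the classical local limit theorem, we recover $W_k$ from a generating function by integration over a circle. Let $N\chi_S=|S|\chi_S$. For $0<z<1$, the operator $z^N$ is a Markov operator, and \cite{TV} controls it. We need it for complex $z$, where there is no positivity.

The substitute for positivity is that $f$ depends on a box only through the connections between its boundary sites. The operator $z^N$ moves functions out of this subspace. Indeed, to first order in $z-1$ it multiplies a crossing function by its number of pivotals, which these connections do not determine. In Section~\ref{s.complex} we show that the resulting loss of norm allows us to bound $z^N$ by a Markov operator. The latter imitates ordinary noise at scales above $|1-z^2|^{-4/3}$.

Section~\ref{s.boundary} handles the boundary, by showing that in any quad only a bounded expected number of boundary boxes of each size are pivotal. In Section~\ref{s.small} we show that a small spectral sample has a universal shape, given by the four-arm incipient infinite cluster. The color symmetry of this measure suppresses the even levels. Section~\ref{s.proof} combines these results with the scaling limit of dynamical percolation.

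Some ideas have precedents. The clustering of small spectral samples was found in \cite[Remark 4.5]{GPS}. The coupling in Lemma~\ref{l.couple} is of the type developed in \cite[Section 3]{GPS13}, and Lemma~\ref{l.layer} is close to the continuity estimates of \cite{SSm}. For $z$ away from $\pm1$ we use a vanishing property on the six neighbors of a site, which survives any operator acting on the other sites. This property is also the basis of the singularity proof in \cite{Sh}.

\section{Some basics}

\subsection{A few general definitions}

Distances between sites are graph distances. The \textbf{box} $\La(x,r)$ is the ball of radius $r$ around $x$, and its \textbf{rim} is the sphere of radius $r$. We write $\La(x,r,s):=\La(x,s)\setminus\La(x,r)$. Radii are rounded to integers, and sums over scales run through powers of $2$. Norms are $L^2$ norms unless indicated otherwise.

Let $N_U\chi_S=|S\cap U|\chi_S$, and let $\E_B$ denote averaging over the bits in $B$. Let $D_xg$ be half the difference between the values of $g$ with $x$ open and with $x$ closed. We have
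\begin{equation}\label{e.basic}
\sum_{S\supseteq E}\widehat g(S)^2=\Bigl\|\prod_{x\in E}D_x\,g\Bigr\|^2,\qquad
\sum_{S\cap B\ne\emptyset}e^{-t|S|}\widehat g(S)^2=\ip h{e^{-tN}h},\quad h:=g-\E_Bg .
\end{equation}
A set $B$ is \textbf{pivotal} for $g$ if $g$ is not constant given the bits outside $B$. The function $h$ above vanishes when $B$ is not pivotal. If $T$ is a Markov operator, such as $e^{-tN_U}$, then $|h|\le a$ implies $|\ip h{Th}|\le\ip a{Ta}$.

Since $f$ is increasing, $p_x:=D_xf$ is the indicator that $x$ is pivotal. Hence
\begin{equation}\label{e.Phi}
\Phi(z):=\sum_{k\ge1}kW_kz^{k-1}=\sum_x\ip{p_x}{z^Np_x}.
\end{equation}

For a set of sites $U$ and $v\in U$, let $\dep_U(v)$ be the distance from $v$ to $U^c$. Let $K^U_v$ be the largest box around $v$ contained in $U$. When $U$ is the lattice quad under discussion, we omit it from the notation. We then let $u_v$ be the indicator that $K_v$ is pivotal for the crossing, and put $\mathcal V_d:=\{v:d\le\dep(v)<2d\}$.

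Fix $\delta>0$ such that $\Om_R$ has diameter at most $R/\delta$ and its opposite sides are at distance more than $10\delta R$. A box of radius $\delta R$ then touches at most two sides, and these are adjacent.

\subsection{Known results}

For $j=2,4,6$, an annulus has \textbf{$j$ arms} if it has $j$ crossings of alternating colors. It has \textbf{three arms} if it has three disjoint crossings, not all of the same color. Besides RSW and the Harris inequality, we use the following results. The shape of the boxes plays no role in them.

\medskip\noindent
\textbf{(A)} For $s\ge2r+10$, the annulus $\La(x,r,s)$ has $j$ arms with probability $\asymp((r+1)/s)^{\xi_j}$, where $\xi_2=\frac14$, $\xi_3=\frac23$, $\xi_4=\frac54$ and $\xi_6=\frac{35}{12}$. This is \cite{SW,DGLZ} together with quasi-multiplicativity \cite{Ke,No}. The probability of two disjoint open crossings is $O(((r+1)/s)^{1/3})$, since its exponent is $0.356\ldots$ \cite{NQSZ}. Finally, by arm separation as in \cite[Section 3]{GPS}, $\E p_x\ge c_\eps R^{-5/4}$ if $\dep(x)\ge\eps R$.

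\medskip\noindent
\textbf{(B)} \cite[Theorem 1.2]{TV} If $0<t\le1$, $r\ge t^{-4/3}$ and $a$ is the indicator of $j$ arms in $\La(x,r,s)$, then $\ip a{e^{-tN}a}\lesssim(r/s)^{2\xi_j}$.

\medskip\noindent
\textbf{(C)} (\cite[Lemmas A.2 and A.3]{SSt}, as combined in the proof of \cite[Lemma 5.7]{GPS}.) For every $\eta>0$ there is $c>0$ such that the following holds for large $s$. Fix the bits in an annulus of outer radius $s$. Suppose that, with conditional probability at least $\eta$, four arms cross it and continue to radius $2s$. Then with conditional probability at least $c$ four such arms continue to radius $8s$, and stay in four prescribed sectors beyond radius $4s$. The same holds inwards, with inner radius $s$ and radii $s/2,s/8,s/4$.

\medskip\noindent
\textbf{(D)} For every $s\ge0$ and either sign, $\sum_{k\ge0}(\pm1)^kW_k\exp(-skR^{-3/4})$ has a limit as $R\to\infty$, which depends only on $\Quad$ and $s$.

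Indeed, this sum is $\E[f(\om_0)f(\pm\om_t)]$ with $t=sR^{-3/4}$, and $-f(-\om)$ is the crossing function of the same quad with its sides rotated. Dynamical percolation on this time scale converges in law in the quad-crossing topology, by \cite{GPS18} and the relation $\alpha_4(R)\sim cR^{-5/4}$ for the four-arm probability \cite{DGLZ}. Crossing events are continuity sets for the limit, and are insensitive to uniformly small changes of the quad \cite[Lemma 5.1]{SSm}.

\medskip\noindent
\textbf{(E)} For the standard discretization of a square, $R^{5/4}\E p_x$ converges when $x/R$ tends to an interior point. This is the convergence of $\E p_x/\alpha_4(R)$ proved by Camia and Feng \cite{CF}, combined with \cite{DGLZ}.

\subsection{Patterns}

The \textbf{pattern} of a box $B$ records the colors of its rim sites, and which of these sites are joined by monochromatic paths in $B$. Let $V_B$ be the space of complex functions of $\om_B$ that depend only on the pattern. Let $P_B$ be the orthogonal projection onto it. A function is \textbf{adapted} to $B$ if it belongs to $V_B$ for each fixed value of the other bits. It is then adapted to every box contained in $B$. The function $f$ is adapted to all boxes in $\Om_R$, and $p_x$ to all boxes in $\Om_R\setminus\{x\}$.

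\begin{lemma}\label{l.pattern}
Let $B'\subset B$ be concentric boxes and $A=B\setminus B'$. If $A$ does not have four arms, then the pattern of $B$ does not depend on $\om_{B'}$. If $A$ has four but not six arms, then the pattern is a function of $\om_A$ and $\psi$. Here $\psi=1$ if the two open crossing clusters of $A$ are joined in $B$, and $\psi=-1$ if the two closed ones are.
\end{lemma}

\begin{proof}
A monochromatic path between rim sites can enter and leave $B'$ only through crossing clusters of $A$. In the first case there is at most one such cluster of each color. In the second case there are two of each color, and by planar duality exactly one pair is joined.
\end{proof}

Suppose that $g$ is adapted to $B$ and $D_{x_1}\cdots D_{x_j}g\ne0$. By the lemma, four arms cross each annulus in $B$ that avoids all the $x_i$ and surrounds at least one of them. Take distinct sites $x,y,w$ within distance $\rho$ of the center of $B$, where $B$ has radius at least $10\rho$, and let $x,y$ be the closest pair. By (A) and independence, the arm events forced by $x,y$ and by $x,y,w$ have probabilities at most
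\begin{equation}\label{e.points}
C(\rho\,|x-y|)^{-5/4}\qquad\text{and}\qquad C(\rho\,|x-y|\,|x-w|)^{-5/4},
\end{equation}
respectively.

\section{Handling the boundary}\label{s.boundary}

\subsection{Static estimates}

In a lattice quad, let $\Gamma$ be a union of two adjacent sides, say the right and the bottom. Let $\gamma$ be the exploration path from the opposite corner, with the left side open and the top closed, stopped when it reaches $\Gamma$. The side on which it ends determines the crossing function.

\begin{lemma}\label{l.end}
Suppose that at some stopping time $\gamma$ is about to reveal the site $v$, and that a path $\sigma\subset\La(v,d)$ of unrevealed sites joins $v$ to $\Gamma$. Then, with conditional probability at least $1-C(d/s)^c$, the path $\gamma$ ends at a vertex of the component of $v$ in $\Om\cap\La(v,s)$. The constants are absolute.
\end{lemma}

\begin{proof}
Continue the present part of $\gamma$ through the hexagons of $\sigma$ to $\Gamma$. This curve divides $\Om$ into two parts. One contains the left side and all revealed open sites. The other contains the top and all revealed closed sites.

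By RSW, with the stated probability $\La(v,d,s)$ contains a circuit whose unrevealed sites in $\Om$ are all closed, and a circuit whose unrevealed sites in $\Om$ are all open. Suppose that the endpoint $X$ of $\gamma$ lies in the second part. An open path joins the left side to $X$, and it can enter the second part only through $\sigma$. After its last visit to $\sigma$ it stays in that part, where the first circuit is entirely closed. So it joins $\sigma$ to $X$ inside $\La(v,s)$. The other case is symmetric.
\end{proof}

We shall need certain subquads of $\Om_R$. Let $x$ be a site, and let $\Gamma'$ be a union of two adjacent sides that do not touch $\La(x,\delta R)$. Take $\dep(x)\le s\le\delta R$. Exactly one of the crosscuts bounding the component of $x$ in $\Om_R\cap\La(x,s)$ separates $x$ from $\Gamma'$. These crosscuts are nested as $s$ increases. Let $\Om(s,s')$ be the lattice quad between the crosscuts of radii $s$ and $s'$, with these as its left and right sides. Any path from the component above to $\Gamma'$ crosses $\Om(s,s')$, and any crossing of $\Om(s,s')$ contains a crossing of $\La(x,s,s')$.

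Let $s(v)$ be the least $s\ge1$ such that the component of $v$ in $\Om_R\cap\La(v,s)$ touches two sides.

\begin{lemma}\label{l.corner}
In $\Om_R$, the probability that $\gamma$ reveals a site $v$ whose component in $\Om_R\cap\La(v,s)$ touches both sides in $\Gamma$ is $O((s/R)^{1/3})$.
\end{lemma}

\begin{proof}
We may assume $s\le\delta R/10$. Among all such components choose one, with center $v^*$, that touches the bottom as far as possible from the bottom right corner. Any other such component either meets it, or is separated by it from the left side and the top. Hence, on the event in question, $\gamma$ reveals a site joined to $v^*$ inside $\La(v^*,3s)$. The two sides of $\gamma$ then give an open and a closed crossing of the quad $\Om(4s,\delta R)$ around $v^*$.

We now switch colors, as in \cite{ADA}. At the cost of a factor $2$, we may specify which of the two crossings is lower. Condition on the lowest open crossing, and reverse the colors above it. This bounds the probability by twice that of two disjoint open crossings, and (A) applies.
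\end{proof}

\begin{lemma}\label{l.sum}
In every lattice quad, $\sum_{v\in\mathcal V_d}\E u_v\le Cd^2$, with an absolute constant. In $\Om_R$, the terms with $s(v)\le s$ add up to $O(d^2(s/R)^{1/3})$.
\end{lemma}

\begin{proof}
Each $K_v$ touches the boundary, so it suffices to sum over sites for which $K_v$ touches a given $\Gamma$. If $u_v=1$, then $\gamma$ visits $K_v$, that is, reveals one of its sites. Lemma~\ref{l.end}, applied at the first visit, gives
\[
\E u_v\le2\,\PP[\gamma\text{ visits }K_v\text{ and ends within distance }Cd\text{ of }v].
\]
The endpoint is this close to only $O(d^2)$ sites. So the sum is at most $Cd^2$ times the probability that $\gamma$ visits one of the boxes involved. This proves the first claim.

For the second, we may assume $s\le\delta R/100$. Let $\Gamma$ consist of the two sides in the definition of $s(v)$. Then $K_v$ lies in the corresponding component and touches $\Gamma$. Now apply Lemma~\ref{l.corner} with $2s$ in place of $s$.
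\end{proof}

\begin{lemma}\label{l.layer}
For some $c>0$, $\PP[\Spec\text{ contains a site of depth at most }d]\lesssim(d/R)^c$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of sites joined to $\Gamma$ by a path of at most $d$ sites in $\Om_R$. Two choices of $\Gamma$ cover all sites of depth at most $d$. Stop $\gamma$ when it is first about to reveal a site $v\in Z$. The path $\sigma$ from $v$ to $\Gamma$ lies in $Z$, so it is unrevealed. Put $f'=1$ if $\sigma$ ends on the right side, and $f'=-1$ otherwise. Lemmas~\ref{l.end} and~\ref{l.corner} with $s=\sqrt{dR}$ give $\PP[f\ne f']\lesssim(d/R)^c$. Since $f'$ does not depend on $\om_Z$, we have $\PP[\Spec\cap Z\ne\emptyset]=\|f-\E_Zf\|^2\le\|f-f'\|^2$.
\end{proof}

\subsection{Adding noise}

\begin{lemma}\label{l.sens}
Fix $M\ge2$. Let $a$ be the indicator of an open crossing, of two arms, or of three arms in $\La(x,s,Ms)$. Then $\|e^{-tN}a-\E a\|\to0$ as $ts^{3/4}\to\infty$ with $t\le1$.
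\end{lemma}

\begin{proof}
Put $\ell=t^{-4/3}$, and cover the annulus with bounded overlap by boxes $b$ of radius $\ell$. By \eqref{e.basic}, the squared norm is at most $\sum_b\ip{1_b}{e^{-tN}1_b}$, where $1_b$ indicates that $b$ is pivotal for $a$. Each of our events is a Boolean combination of events of the form ``there are $j$ disjoint crossings of a given color'', with $j\le2$. So it suffices to bound the sum for such an event, say with open crossings.

Suppose that $b$ is pivotal. With $b$ closed, Menger's theorem gives a circuit around the hole that passes through $b$ and has at most $j-1$ open sites. With $b$ open, some open crossing avoids this exceptional site, and so meets the circuit only in $b$. Let $D\ge\ell$ be the distance from $b$ to the boundary of the annulus, rounded up. The circuit and the crossing give four arms around $b$ at scales from $\ell$ to $D\wedge(s/2)$, and three arms from there to $s/2$. Only the scale containing the exceptional site may have to be omitted. Summing over this scale in each of the two configurations, we get from (B) that
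\[
\ip{1_b}{e^{-tN}1_b}\lesssim\log^2(s/\ell)\,(\ell/D)^{5/2}(D/s)^{4/3}.
\]
There are $O(sD/\ell^2)$ boxes at distance of order $D$. The total is $O((\ell/s)^{1/3}\log^2(s/\ell))$.
\end{proof}

\begin{proposition}\label{p.boundary}
Let $1\le\ell\le R$, $t=\ell^{-3/4}$, $\ell'=\ell\vee d$ and $m\ge1000$. For $v\in\mathcal V_d$ there is an indicator $b_v\ge u_v$, depending only on the bits outside $\La(v,\ell')$, such that
\begin{equation}\label{e.boundary}
\sum_{v\in\mathcal V_d}(\E u_v)^{1-1/m}\,\|e^{-tN}b_v\|_m^{0.99}\le C_m\,d^2\,(\ell'/R)^{0.55}(\ell'/d)^{2/m}.
\end{equation}
If $\ell'\ge\delta R$, we may take $b_v=1$. In particular, by H\"older's inequality, the right side of \eqref{e.boundary} bounds $\sum_{v\in\mathcal V_d}\ip{u_v}{e^{-tN}u_v}$.
\end{proposition}

\begin{proof}
If $u_v=1$, then disjoint arms join $K_v$ to the four sides. Three of them reach distance $s(v)-1$, and two of opposite colors reach distance $\delta R$. Take consecutive annuli of ratio $M$ around $v$, from radius $C\ell'$ to radius $\delta R$. Let $b_v$ indicate that those of outer radius less than $s(v)$ have three arms, and that the others have two arms.

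For the indicator $a$ of any one of these events, Chebyshev's inequality and Lemma~\ref{l.sens} give
\[
\E(e^{-tN}a)^m\le(2\E a)^m+\|e^{-tN}a-\E a\|^2/(\E a)^2\le(3\E a)^m,
\]
provided that $C=C(M,m)$ is large. Different annuli are independent. Fix $M$ large, and suppose that $s(v)\asymp s$. Then (A) gives
\[
\|e^{-tN}b_v\|_m\le C_m(\ell'/s')^{0.66}(s'/R)^{0.249},\qquad s':=s\vee\ell'.
\]
There are $O(R^2)$ sites in all. So Lemma~\ref{l.sum} and H\"older's inequality give
\[
\sum_{v\in\mathcal V_d,\ s(v)\asymp s}(\E u_v)^{1-1/m}\lesssim d^2(s/R)^{0.333}(R/d)^{2/m}.
\]
The resulting sum over $s$ is dominated by $s\asymp\ell'$, and is $O_m(d^2(\ell'/R)^{0.579}(R/d)^{2/m})$. This implies \eqref{e.boundary}.
\end{proof}

\section{Complex noise}\label{s.complex}

In this section $|z|\le1$ and $\vt:=\min(|1-z|,|1+z|)>0$. Our goal is the following bound.

\begin{proposition}\label{p.complex}
There is $c>0$ such that for all $k\ge1$ and $|z|=e^{-1/k}$, with $L:=k^{4/3}\wedge R$,
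\[
|\Phi(z)|\lesssim L^{5/4}R^{-1/2}\,(1+L^{3/4}\vt)^{-1-c}.
\]
\end{proposition}

\subsection{A single box}

Given integers $\lambda\ge10$ and $r\ge2$, consider concentric boxes $B_0\subset B_1\subset B_2\subset B$ of radii $r$, $2r$, $2\lambda r$ and $\rho:=2\lambda^2r$. We call $B_0$ the \textbf{core} of $B$. Put $A=B\setminus B_2$ and $A'=B_2\setminus B_1$. Let $F_x$ be the event that flipping $x$ changes the pattern of $B$.

\begin{lemma}\label{l.box}
For every $\eps>0$ there are $\lambda$ and $c,C>0$ with the following property. For each $z$ there are $r\in[c\vt^{-4/3},C\vt^{-4/3}]$ and an event $\G$, depending only on $\om_A$, such that
\begin{align}
\sum_{x\in B_0}\PP[F_x\setminus\G]&\le\eps\,r^2\rho^{-5/4},\label{e.bad}\\
\|P_Bz^Nh\|^2&\le\|h\|^2-2c\vt\,\ip h{1_\G N_{B_0}h}\qquad\text{for all }h\in V_B.\label{e.loss}
\end{align}
Moreover, \eqref{e.loss} also holds with $\bar z$ in place of $z$.
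\end{lemma}

\begin{proof}
The last claim follows by complex conjugation. The operator $(-1)^N$ reverses all colors and commutes with $P_B$. So we may assume $\vt=|1-z|$.

\smallskip\noindent\emph{Step 1: reduction to a crossing function.}
Functions in $V_B$ are adapted to $B_2$, and $z^{N_A}$ is a contraction commuting with $P_{B_2}$. Therefore
\[
\|P_Bz^Nh\|\le\|P_{B_2}z^{N_{B_2}}h\|,
\]
and the right side can be computed conditionally on $\om_A$.

The event $\G$ will imply that $A$ has four but not six arms. Fix such an $\om_A$. Let $\psi$ be the function of $\om_{B_2}$ from Lemma~\ref{l.pattern}, and put $\psi^0=\psi-\E\psi$. Then $h=h_0+h_1\psi^0$ with constants $h_0,h_1$. The operator $P_{B_2}z^N$ fixes constants and preserves mean zero. Thus it suffices to prove, on $\G$, that
\begin{equation}\label{e.goal}
\|\psi^0\|^2-\|P_{B_2}z^N\psi^0\|^2\ge2c\vt I,\qquad I:=\sum_{x\in B_0}\PP[x\text{ is pivotal for }\psi\mid\om_A].
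\end{equation}
The left side is at least $\dist(z^N\psi,V_{B_2})^2$.

\smallskip\noindent\emph{Step 2: the pattern does not determine the number of pivotals.}
We keep $\om_A$ fixed, and claim that for $r\ge3$,
\begin{equation}\label{e.J}
\dist(N\psi,V_{B_2})\ge c_1J,\qquad J:=\sum_{x\in B_0}\PP[x\text{ is pivotal for }\psi,\ A'\text{ does not have six arms}\mid\om_A],
\end{equation}
with $c_1>0$ absolute. We have $N\psi=\psi Y$, where $Y$ is the number of pivotals of $\psi$. Let $Y_0$ be the number of those in $B_0$.

Reveal $\om_{A'}$. If $A'$ has four but not six arms, call its closed crossing clusters $C_1$ and $C_2$, and reveal the closed cluster of $C_1$ in $B_2$ with its open neighbors. Otherwise reveal everything. By Lemma~\ref{l.pattern}, the revealed information $\F$ determines the pattern of $B_2$, and hence $\psi$. So $\dist(N\psi,V_{B_2})^2\ge\E\Var(Y\mid\F)$.

Let $E\in\F$ be the event that $A'$ has four but not six arms, that $C_1$ and $C_2$ are not joined, and that $\psi=1$. On $E$, the pivotality of each site is a decreasing event of the unrevealed bits. By Harris, $Y_0$ and $Y-Y_0$ are positively correlated given $\F$. Consequently, on $E$,
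\[
\Var(Y\mid\F)\ge\Var(Y_0\mid\F)\ge\PP[Y_0=0\mid\F]\;\E[Y_0\mid\F]^2 .
\]
A pivotal in $B_0$ must neighbor the closed cluster of $C_2$, all of whose sites in $B_1$ are unrevealed. This is impossible if some circuit in $B_1$ around $B_0$ and its neighbors has all its unrevealed sites open. So $\PP[Y_0=0\mid\F]\ge c$ on $E$, by RSW.

Finally, if $x\in B_0$ is pivotal and $A'$ does not have six arms, then $E$ holds exactly when $x$ is open. Thus $\E[Y_01_E]=J/2$, and Jensen's inequality gives \eqref{e.J}.

\smallskip\noindent\emph{Step 3: small $\vt$.}
Let $\eta,\beta>0$ be small constants. Suppose that $\vt\le\beta/2$, and take $r=\lceil(\beta/\vt)^{4/3}\rceil$. Put $\mu:=\ip\psi{N^3\psi}$, a function of $\om_A$. Let $\G$ be the event that $A$ has four but not six arms, $J\ge\eta r^{3/4}$, and $\mu\le\eta^{-1}r^{9/4}$.

A site that is pivotal for $\psi$ changes the pattern of $B$. So summing \eqref{e.points} over triples gives $\E\mu\le C_\lambda r^{9/4}$, where we set $\mu=0$ if $\psi$ is undefined. Also $I\le\mu^{1/3}$. By (A), the configurations with six arms in $A$ or in $A'$ contribute at most
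\[
Cr^2\,r^{-5/4}\lambda^{-5/4}\lambda^{-35/12}\le C'\lambda^{-5/3}r^2\rho^{-5/4}
\]
to the left side of \eqref{e.bad}. The others contribute at most
\[
\eta r^{3/4}+\E[\mu^{1/3};\ \mu>\eta^{-1}r^{9/4}]\le(\eta+C_\lambda\eta^{2/3})\,r^{3/4}.
\]
Choosing first $\lambda$ and then $\eta$, we obtain \eqref{e.bad}.

For integers $n\ge0$ we have $|z^n-1-n(z-1)|\le\min(n^2\vt^2/2,\,2n\vt)\le(n\vt)^{3/2}$. Since $\beta\le\vt r^{3/4}\le2\beta$, it follows that on $\G$,
\[
\dist(z^N\psi,V_{B_2})\ge c_1\vt J-\vt^{3/2}\mu^{1/2}\ge c_1\eta\beta-(2\beta)^{3/2}\eta^{-1/2}\ge c_1\eta\beta/2
\]
if $\beta$ is small enough. On $\G$ we also have $\vt I\le2\beta\eta^{-1/3}$. This proves \eqref{e.goal}.

\smallskip\noindent\emph{Step 4: $\vt\ge\beta/2$.}
Take $r=2$, and let $\G$ be the event that $A$ has four but not six arms. Then \eqref{e.bad} holds as before. There are finitely many $\om_A$, and $z$ ranges over a compact set. So we need only show that the left side of \eqref{e.goal} is positive when $I>0$. This is clear if $|z|<1$.

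Let $|z|=1$, and suppose that $z^N\psi\in V_{B_2}$. Choose $x\in B_0$ with $D_x\psi\not\equiv0$, and let $H$ be the cycle formed by its six neighbors. By Lemma~\ref{l.pattern}, $D_xz^N\psi=z\,z^ND_x\psi$ vanishes whenever $H$ has at most two color changes. An operator acting on the sites outside $H$ preserves this property, so $z^{N_H}D_x\psi$ has it as well. Fix the bits outside $H$ so that $D_x\psi$ is the indicator of a nonempty set of colorings of $H$. Each of these has at least four color changes, and hence two, three or four closed sites. Let $n_j$ be the number of them with $j$ closed sites.

The kernel of $z^{N_H}$ is a nonzero multiple of $w^{\text{Hamming distance}}$, where $w=(1-z)/(1+z)$ is nonzero and purely imaginary. Vanishing at the open coloring says that $n_2w^2+n_3w^3+n_4w^4=0$. So $n_3=0$ and $n_2=|w|^2n_4$. The closed coloring gives $n_4=|w|^2n_2$. Hence $w^2=-1$ and $n_2=n_4>0$. Now sum over the six colorings with one closed site:
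\[
0=n_2(2w+4w^3)+n_4(4w^3+2w^5)=-4n_2w.
\]
This is a contradiction.
\end{proof}

\subsection{Many boxes}

For a box as in Lemma~\ref{l.box} and $0\le u\le c\vt$, put $T_B:=\exp(-u1_\G N_{B_0})$. This is a self-adjoint Markov operator: it runs the dynamics on the core for time $u$ if $\G$ holds, and does nothing otherwise. Let $Z_B$ be the restriction of $P_Bz^N$ to $V_B$, and write $|Z|=(Z^*Z)^{1/2}$. By \eqref{e.loss}, as quadratic forms on $V_B$,
\[
|Z_B|\le\tfrac12(1+Z_B^*Z_B)\le1-u1_\G N_{B_0}\le T_B .
\]
The same bound holds for $|Z_B^*|$.

Inequalities between positive operators can be tensorized, and polar decomposition gives $|\ip g{Zg}|^2\le\ip g{|Z|g}\ip g{|Z^*|g}$. Consequently, if $g$ is adapted to each of some disjoint boxes $B$, and $O$ is any set of sites outside these boxes, then
\begin{equation}\label{e.dom}
|\ip g{z^Ng}|\le\ip g{Tg},\qquad T:=|z|^{N_O}\prod_BT_B .
\end{equation}

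The next lemma says that suitably placed boxes imitate ordinary noise.

\begin{lemma}\label{l.imitate}
Given $C_0,K,\eps>0$, there is $C$ such that the following holds for $s\ge C\vt^{-4/3}$. Let $U$ be a subset of a box of radius $s$. Let $a$ be an indicator that is adapted to all boxes in $U$ and satisfies
\begin{equation}\label{e.H}
\sum_{v:\ d\le\dep_U(v)<2d}\PP[K_v^U\text{ is pivotal for }a]\le C_0\,d^2(s/d)^{1/2}\qquad\text{for all }d.
\end{equation}
Then there are disjoint boxes $B\subset U$ and operators $T_B$ as above such that, with $\tau=Ks^{-3/4}$,
\[
\Bigl\|\prod_BT_B\,a-e^{-\tau N_U}a\Bigr\|\le\eps .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.box} with a small parameter $\eps_1$. Give the sites independent uniform labels. Select the box $\La(v,\rho)$ if it lies in $U$ and the label of $v$ is the largest in $\La(v,2\rho)$. The selected boxes are disjoint. Let $\mathcal M$ be the union of their cores.

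Let $U^\circ$ be the set of sites with $\dep_U>50\rho$. Each of them lies in $\mathcal M$ with probability $q=|B_0|/|\La(v,2\rho)|\asymp\lambda^{-4}$, and these events are independent for sites at distance more than $6\rho$. Take $u=\tau/q$. This is at most $c\vt$ if $C$ is large.

From \eqref{e.H}, (A) and Lemma~\ref{l.pattern} we get
\begin{equation}\label{e.Hsum}
\sum_{v:\ \La(v,\rho)\subset U}\PP[\La(v,\rho)\text{ is pivotal for }a]\lesssim C_0\,\rho^{5/4}s^{3/4},\qquad
\sum_{y\in U\setminus U^\circ}\|D_ya\|^2\lesssim C_0\,\rho^{1/4}s^{1/2},
\end{equation}
with absolute implied constants. We shall twice use that $|e^{-x}-e^{-y}|^2\le|x-y|$ for $x,y\ge0$.

First we remove the events $\G$. The operators $\sum_B1_\G N_{B_0}$ and $N_{\mathcal M}$ commute, so
\[
\Bigl\|\prod_BT_B\,a-e^{-uN_{\mathcal M}}a\Bigr\|^2\le u\sum_B\sum_{y\in B_0}\E[1_{\G^c}(D_ya)^2].
\]
If $y\in B_0$ is pivotal for $a$, then $F_y$ holds and $B$ is pivotal for $a$. The latter event is independent of $\om_B$. By \eqref{e.bad} and \eqref{e.Hsum}, the average of the right side over the labels is at most a constant times
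\[
\frac\tau{|B_0|}\,\eps_1r^2\rho^{-5/4}\,C_0\rho^{5/4}s^{3/4}\lesssim C_0K\eps_1 .
\]
Fix $\eps_1$ so that this is small. This also fixes $q$.

Next we replace $uN_{\mathcal M}$ by $\tau N_U$. For a set $S$, let $n(S)$ count the pairs $(y,y')$ in $S\cap U^\circ$ with $|y-y'|\le6\rho$. The variance of $|S\cap U^\circ\cap\mathcal M|$ is at most $n(S)$. Hence the average of $\|e^{-uN_{\mathcal M}}a-e^{-\tau N_U}a\|^2$ is at most
\[
u\sum_S\widehat a(S)^2\bigl(2|S\cap U\setminus U^\circ|+n(S)^{1/2}\bigr).
\]
By \eqref{e.points}, and \eqref{e.Hsum} at radius $20\rho$, we have $\sum_S\widehat a(S)^2n(S)\lesssim C_0(\rho s)^{3/4}$. So the last display is $O((\rho/s)^{1/4})$, which is small if $C$ is large. Some choice of the labels therefore makes both errors small.
\end{proof}

\subsection{Proof of Proposition~\ref{p.complex}}

Put $r_*:=\vt^{-4/3}\wedge L$ and $t:=1/k$. We must show that, for some $c>0$,
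\begin{equation}\label{e.target}
|\Phi(z)|\lesssim r_*^{3/4}(r_*/L)^c(L/R)^{1/2}.
\end{equation}
Fix $x\in\mathcal V_d$. We apply \eqref{e.dom} to $g=p_x$, with $O=\La(x,L)^c$ and with boxes in $\La(x,L)$ to be chosen below. Each box will lie inside $K_x$ or outside it. Let $a_x$ be the indicator of four arms in $K_x\setminus\{x\}$. Since $p_x\le a_xu_x$,
\begin{equation}\label{e.split}
|\ip{p_x}{z^Np_x}|\le\ip{a_x}{Ta_x}\,\ip{u_x}{Tu_x}.
\end{equation}

\smallskip\noindent\emph{Inside $K_x$.}
Let $a$ be the indicator of four arms in $U=\La(x,s/M,s)$. Equivalently, $U$ has two open crossing clusters, so $a$ is adapted to all boxes in $U$.

To check \eqref{e.H}, fill a pivotal box so that $a=1$. Two crossing clusters of the same color cannot both avoid the box and its neighbors, since they would survive any refilling. Neither can two consecutive clusters, one open and one closed: the open one would survive, and so would the open crossing along the far side of the closed one. Hence at least three crossing clusters, of both colors, come to the box. This gives three arms from the box to distance $s/5$. The sum in \eqref{e.H} at depth $d'$ is thus $O(sd'(d'/s)^{2/3})$, as required.

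Apply Lemma~\ref{l.imitate} with $K=M^{3/4}$, and then (B). If $M$ is a large constant and $s\ge C\vt^{-4/3}$, we can choose boxes in $U$ so that $\ip a{Ta}\le CM^{-5/2}+\eps\le M^{-9/4}$. Do this in consecutive annuli from radius $Cr_*$ to radius $d_*:=d\wedge L$. Use (A) at smaller radii, and (B) from $L$ to $d$. The result is
\begin{equation}\label{e.inner}
\ip{a_x}{Ta_x}\lesssim d_*^{-5/4}\,\min(1,r_*/d_*)\,(d_*/d)^{5/2}.
\end{equation}

\smallskip\noindent\emph{Deep sites.}
If $d\ge L$, we place no boxes outside $K_x$. By Proposition~\ref{p.boundary}, the sites of $\mathcal V_d$ contribute to \eqref{e.Phi} at most a constant times
\[
L^{-5/4}(r_*/L)(L/d)^{5/2}\,d^2(d/R)^{0.55}=r_*^{3/4}(r_*/L)^{1/4}(L/R)^{1/2}(d/R)^{0.05}.
\]
The sum over $d$ satisfies \eqref{e.target}.

\smallskip\noindent\emph{Shallow sites.}
Let $d<L$, and fix a large $m$. For dyadic $s$ from $C(d\vee r_*)$ to $\delta L/4$, consider the disjoint quads $\Om(s,2s)$ around $x$, with $C=C(m)$ large. Let $g_s$ be the indicator of an open crossing of $\Om(s,2s)$. Then $u_x\le\prod_sg_s$.

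We check \eqref{e.H} for $g_s$ and $U=\Om(s,2s)\cap\La(x,s,2s)$. Consider the sites with depth of order $d_1$ in $U$, and depth of order $d_2\ge d_1$ in $\Om(s,2s)$. Unless $d_2\asymp d_1$, they lie within distance $2d_1$ of the boundary of the annulus, and so there are $O(sd_1)$ of them. By (A) and Lemma~\ref{l.sum}, the sum in \eqref{e.H} is at most a constant times
\[
\sum_{d_2\ge d_1}(d_1/d_2)^{5/4}\min(sd_1,d_2^2)\lesssim d_1^2(s/d_1)^{3/8}.
\]

Now $g_s$ is at most the indicator $g_s^*$ of an open crossing of $\La(x,s,2s)$, and $\E g_s^*\le1-c_0$ by RSW. With $\tau=Ks^{-3/4}$, we have $e^{-\tau N_U}g_s\le e^{-\tau N}g_s^*$. For large $K$, Lemma~\ref{l.sens} makes the right side as close in $L^2$ to $\E g^*_s$ as we wish. So Lemma~\ref{l.imitate} provides boxes in $U$ with $\|Tg_s\|_m\le1-c_0/2$. The additional factor $e^{-tN_O}$ in $T$ can only decrease this norm. By independence,
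\[
\Bigl\|T\prod_sg_s\Bigr\|_m\le C_m\bigl((d\vee r_*)/L\bigr)^{100c_2},
\]
where $c_2\in(0,1/4)$ does not depend on $m$.

Let $b_x$ be as in Proposition~\ref{p.boundary}, with $\ell=L$. Then $Tb_x=e^{-tN}b_x$, and $Tu_x$ is bounded both by $Tb_x$ and by $T\prod_sg_s$. Hence
\[
\ip{u_x}{Tu_x}\le(\E u_x)^{1-1/m}\|Tu_x\|_m\le C_m\,(\E u_x)^{1-1/m}\,\|e^{-tN}b_x\|_m^{0.99}\bigl((d\vee r_*)/L\bigr)^{c_2}.
\]
Take $m\ge4/c_2$. By \eqref{e.boundary}, \eqref{e.split} and \eqref{e.inner}, the shallow sites contribute at most a constant times
\[
(L/R)^{1/2}\sum_{d<L}d^{3/4}\min(1,r_*/d)\Bigl(\frac{d\vee r_*}L\Bigr)^{c_2}\Bigl(\frac Ld\Bigr)^{2/m}
\lesssim(L/R)^{1/2}\,r_*^{3/4}(r_*/L)^{c_2/2}.
\]
This proves \eqref{e.target}.\qed

\section{The shape of a small spectral sample}\label{s.small}

In this section $t\in(0,1]$ and $\ell=t^{-4/3}$. The notation $o(\cdot)$ refers to the limit $R/\ell\to\infty$.

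\subsection{Clustering}

\begin{lemma}\label{l.cluster}
Let $\eps\in(0,\delta)$ and $K\ge10$. Then
\begin{align}
\E\bigl[e^{-t|\Spec|};\ \Spec\text{ has a site of depth}\le\eps R\bigr]&\le(C\eps^{0.05}+o(1))\,(\ell/R)^{1/2},\label{e.edge}\\
\E\bigl[e^{-t|\Spec|};\ \Spec\text{ has no such site},\ \operatorname{diam}\Spec>K\ell\bigr]&\le C_\eps K^{-1/2}(\ell/R)^{1/2}.\label{e.diam}
\end{align}
\end{lemma}

\begin{proof}
Let $d_0=R(\ell/R)^{1/c}$, with $c$ from Lemma~\ref{l.layer}. The sites of depth at most $d_0$ contribute $O(\ell/R)$ to \eqref{e.edge}.

Suppose that $\Spec$ meets $\mathcal V_d$, where $d_0/2\le d<10\ell$. Then it meets $K_v$ for at least $cd^2$ sites $v$ of depth comparable to $d$. By \eqref{e.basic} and Proposition~\ref{p.boundary}, this case contributes $O_m((\ell/R)^{0.55}(\ell/d)^{2/m})$. For large $m$, the sum over these $d$ is $o((\ell/R)^{1/2})$.

If $\Spec$ meets $\mathcal V_d$ with $d\ge10\ell$, then it meets $\La(v,\ell)$ for at least $c\ell^2$ such sites $v$. This box is pivotal only if $u_v=1$ and $K_v\setminus\La(v,\ell)$ has four arms. By (B) and Proposition~\ref{p.boundary}, the contribution is at most a constant times
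\[
\ell^{-2}(\ell/d)^{5/2}d^2(d/R)^{0.55}=(\ell/R)^{1/2}(d/R)^{0.05}.
\]
Summing over $d\le\eps R$ gives \eqref{e.edge}.

For \eqref{e.diam}, cover the sites of depth more than $\eps R$ by boxes of radius $\ell$, with bounded overlap. Then $\Spec$ meets two boxes $b,b'$ at some distance $D\gtrsim K\ell$. The sets meeting both boxes contribute $\ip h{e^{-tN}h}$, where $h=(1-\E_b)(1-\E_{b'})f$. If $h\ne0$, then there are four arms around each box up to distance $(D\wedge\eps R)/3$, and around both boxes from $2D$ to $\eps R/2$. By (B), the total is at most
\[
C_\eps\sum_{D\gtrsim K\ell}(R/\ell)^2(D/\ell)^2(\ell/D)^5(D/R)^{5/2}\lesssim C_\eps K^{-1/2}(\ell/R)^{1/2}.\qedhere
\]
\end{proof}

\subsection{The view from a pivotal site}

\begin{lemma}\label{l.couple}
There is a law $\nu$ for the bits other than $\om_0$, independent of $\Quad$ and invariant under $\om\mapsto-\om$, with the following property. Fix $\eps>0$. As $R/\rho\to\infty$, uniformly over $x$ of depth at least $\eps R$, the law of $(\om_{x+y})_{0<|y|\le\rho}$ given that $x$ is pivotal is within $o(1)$ in total variation of the corresponding marginal of $\nu$.
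\end{lemma}

\begin{proof}
We compare two such conditional laws, from possibly different quads of sizes $R\le R'$, with both pivotal sites moved to $0$. Put $s_j=(100\lambda)^{-j}\eps R$ and $A_j=\La(0,s_j,\lambda s_j)$. Call a coloring $\xi$ of $A_j$ \emph{regular} if it has four but not six arms, and if both the inward and the outward hypotheses of (C) hold for it with parameter $\eta$. By (A) and independence, under either conditional law $A_j$ is irregular with probability at most $C_\eps(\lambda^{-5/3}+\eta\lambda^{5/4})$. Given $\eps'\in(0,1/2)$, choose $\lambda$ and then $\eta$ so that this is at most $\eps'$.

Condition also on the bits outside $\La(0,s_j)$, and suppose that $A_j$ has a regular coloring $\xi$. Let $\psi_\xi$ be the function from Lemma~\ref{l.pattern}. The bits in $\La(0,s_j)$ are then distributed as percolation conditioned on $0$ being pivotal for $\psi_\xi$. This law depends only on $\xi$. Under it, a regular coloring $\xi'$ of $A_{j+1}$ has probability
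\[
\PP[\xi']\ \frac{\PP[0\text{ is pivotal for }\psi_{\xi'}\mid\xi']\ \ \PP[\La(0,s_{j+1})\text{ is pivotal for }\psi_\xi\mid\xi,\xi']}{\PP[0\text{ is pivotal for }\psi_\xi\mid\xi]}.
\]
The denominator is $O(s_j^{-5/4})$. The second factor in the numerator is bounded below: extend the arms of $\xi$ and of $\xi'$ into the same four sectors by (C), and join them there by RSW and Harris. The first factor, averaged over the regular $\xi'$, is at least $cs_j^{-5/4}$. This follows from (A), because $A_{j+1}$ is regular with conditional probability at least $1/2$.

Thus the laws of $\xi'$ that arise from regular $\xi$ all dominate a single measure on regular colorings, of mass $c'>0$. Sample the two configurations from the outside in. Whenever both are regular in $A_j$, we can make them equal and regular in $A_{j+1}$ with probability $c'$. If this succeeds, we make them equal inside as well. By Markov's inequality, with probability at least $1-4\eps'$, at least half of the first $n$ annuli are regular in both configurations. So the two laws on $\La(0,s_{n+1})$ are at distance at most $4\eps'+(1-c')^{n/2}$.

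This gives the existence and universality of $\nu$, and the stated uniformity. Reversing the colors turns pivotality for a quad into pivotality for the same quad with its sides rotated. So $\nu$ is symmetric.
\end{proof}

Define
\[
w_k:=\frac1k\sum_{0\notin S,\ |S|=k-1}\nu(\chi_S)^2,\qquad G(z):=\sum_{k\ge1}kw_kz^{k-1}.
\]
Clearly $w_1=1$. By the symmetry of $\nu$, $w_k=0$ for even $k$, so $G$ is an even function. Finiteness is established in the next proof.

\begin{proposition}\label{p.univ}
We have $W_1\asymp R^{-1/2}$, $G(e^{-t})\lesssim t^{-5/3}$, and
\[
\sum_{k\ge1}ke^{-tk}\,|W_k-W_1w_k|=o(t^{-5/3}R^{-1/2}).
\]
\end{proposition}

\begin{proof}
Since $W_1=\sum_x(\E p_x)^2$, the first claim follows from (A) and from \eqref{e.edge} with $t=1$. These also show that the sites of depth at most $\eps R$ carry a fraction $O(\eps^{0.05})+o(1)$ of $W_1$.

Let $\rho=K\ell$ and $\dep(x)>\eps R$. Let $M_x$ and $M$ be the densities of the two laws in Lemma~\ref{l.couple} with respect to the uniform measure. For $S\subseteq\La(0,\rho)\setminus\{0\}$,
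\begin{equation}\label{e.coef}
\widehat f\bigl(x+(S\cup\{0\})\bigr)=\E p_x\cdot\widehat M_x(S),\qquad\widehat M(S)=\nu(\chi_S).
\end{equation}
By (A), we have $M_x\le C_\eps\rho^{5/4}$, and hence $M\lesssim\rho^{5/4}$. So $\|M\|^2\lesssim\rho^{5/4}$, and Lemma~\ref{l.couple} gives $\|M_x-M\|^2=o(\rho^{5/4})$. Since $\ell^{5/4}=t^{-5/3}$, for fixed $K$ and $\eps$ we obtain
\begin{equation}\label{e.close}
\sum_S\bigl|\widehat M_x(S)^2-\widehat M(S)^2\bigr|=o(t^{-5/3}).
\end{equation}

We have $ke^{-tk}\le(2/t)e^{-tk/2}$. Thus Lemma~\ref{l.cluster} remains true with $|\Spec|e^{-t|\Spec|}$ on the left and $t^{-5/3}R^{-1/2}$ in place of $(\ell/R)^{1/2}$ on the right. Use this version of \eqref{e.diam} for one fixed quad and one fixed $\eps$, and let $R\to\infty$ with $t$ fixed. By \eqref{e.coef} and Fatou's lemma,
\begin{equation}\label{e.nutail}
\sum_{S\not\subseteq\La(0,K\ell)}e^{-t|S|}\nu(\chi_S)^2\lesssim K^{-1/2}t^{-5/3}.
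\end{equation}
Together with the bound on $\|M\|$, this proves the second claim.

For the third, let $\varphi_k=e^{-tk}\operatorname{sign}(W_k-W_1w_k)$, and write
\[
\sum_kk\varphi_kW_k=\sum_x\sum_{S\ni x}\varphi_{|S|}\widehat f(S)^2 .
\]
Keep only the terms with $\dep(x)>\eps R$ and $S\subseteq\La(x,K\ell)$. By Lemma~\ref{l.cluster}, the error is
\[
O\bigl(\eps^{0.05}+C_\eps K^{-1/2}+o(1)\bigr)\,t^{-5/3}R^{-1/2}.
\]
By \eqref{e.coef}, \eqref{e.close} and \eqref{e.nutail}, the remaining sum equals $W_1\sum_kk\varphi_kw_k$, up to an error of the same form. Let $R/\ell\to\infty$, then $K\to\infty$, and then $\eps\to0$.
\end{proof}

\section{The weights at individual levels}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
For integers $k,n\ge1$, Cauchy's formula on the circle $|z|=e^{-1/n}$ gives
\begin{equation}\label{e.invert}
kW_ke^{-(k-1)/n}=\frac1{2\pi n}\int_{-\pi n/2}^{\pi n/2}\Bigl[\Phi\bigl(e^{-(1-iy)/n}\bigr)+(-1)^{k-1}\Phi\bigl(-e^{-(1-iy)/n}\bigr)\Bigr]e^{-iy(k-1)/n}\,dy .
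\end{equation}
In the integrand, $\vt\gtrsim|y|/n$.

\smallskip\noindent\emph{Part (i).}
Take $n=k$. Proposition~\ref{p.complex} gives $kW_k\lesssim(L/R)^{1/2}\le k^{2/3}R^{-1/2}$.

\smallskip\noindent\emph{Part (iii).}
By (A) and Lemma~\ref{l.sum},
\begin{equation}\label{e.mean}
\E|\Spec|=\sum_x\E p_x\lesssim\sum_{d\lesssim R}d^{-5/4}d^2\lesssim R^{3/4}.
\end{equation}
So $|\Spec|/R^{3/4}$ is tight. By (D), it converges in law, jointly with the parity of $|\Spec|$. Call its limit $\sigma$.

Take $n=\lfloor R^{3/4}\rfloor$. Then $n^{-1}\Phi(\pm e^{-(1-iy)/n})$ converges for each $y$. By Proposition~\ref{p.complex}, it is $O((1+|y|)^{-1-c})$. So the right side of \eqref{e.invert} equals $F_+(k/n)+(-1)^{k-1}F_-(k/n)+o(1)$, uniformly in $k$. Here $F_\pm$ are Fourier transforms of integrable functions, and hence are continuous. This proves (iii) when $k/n$ lies in a compact subset of $(0,\infty)$. For large $k/n$, both $R^{3/4}W_k$ and its limit are small by (i).

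\smallskip\noindent\emph{The constants.}
Let $t=sR^{-3/4}$. As $R\to\infty$, we have $t\Phi(e^{-t})\to g(s):=\E[s\sigma e^{-s\sigma}]$. Proposition~\ref{p.univ} therefore gives
\begin{equation}\label{e.match}
\lim_{s\to\infty}\ \limsup_{R\to\infty}\ \bigl|\,s^{2/3}g(s)-R^{1/2}W_1\cdot t^{5/3}G(e^{-t})\,\bigr|=0 .
\end{equation}
First let $\Quad$ be a square. Then $R^{1/2}W_1$ has a positive finite limit, by (A), (E) and \eqref{e.edge}. Since $g(s)$ does not depend on $R$, \eqref{e.match} shows that the upper and lower limits of $t^{5/3}G(e^{-t})$ as $t\to0$ coincide. Thus
\begin{equation}\label{e.G}
G(e^{-t})\sim\kappa't^{-5/3},\qquad t\to0 .
\end{equation}
The constant $\kappa'$ is finite by Proposition~\ref{p.univ}. It is positive because \eqref{e.gps} gives $\PP[0<\sigma\le u]\asymp u^{2/3}$ for the square, and hence $g(s)\gtrsim s^{-2/3}$.

For a general quad, \eqref{e.match} and \eqref{e.G} now show that $R^{1/2}W_1$ converges. Its limit is $A(\Quad):=\lim_{s\to\infty}s^{2/3}g(s)/\kappa'$, which depends only on $\Quad$. It lies in $(0,\infty)$ by Proposition~\ref{p.univ}.

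\smallskip\noindent\emph{Part (ii).}
For fixed $k$, Proposition~\ref{p.univ} with $t=1$ gives $R^{1/2}W_k\to A(\Quad)w_k$.

Now let $k\to\infty$ with $k=o(R^{3/4})$. Since $G$ has nonnegative coefficients, \eqref{e.G} and Vitali's theorem give $k^{-5/3}G(e^{-\zeta/k})\to\kappa'\zeta^{-5/3}$ for $\operatorname{Re}\zeta>0$. Recall that $G$ is even. Proposition~\ref{p.univ} with $t=1/k$ then shows that, for both signs and each $y$,
\[
k^{-5/3}R^{1/2}\,\Phi\bigl(\pm e^{-(1-iy)/k}\bigr)\to A(\Quad)\,\kappa'(1-iy)^{-5/3}.
\]
Proposition~\ref{p.complex} allows dominated convergence in \eqref{e.invert} with $n=k$. Since
\[
\frac1{2\pi}\int_{\mathbb R}(1-iy)^{-5/3}e^{-iy}\,dy=\frac{e^{-1}}{\Gamma(5/3)},
\]
we obtain
\[
k^{1/3}R^{1/2}W_k=A(\Quad)\,\kappa\,1_{\{k\text{ odd}\}}+o(1),\qquad\kappa:=\frac{2\kappa'}{\Gamma(5/3)}.
\]
This holds along every sequence with $k\to\infty$ and $k=o(R^{3/4})$. Letting $R$ grow fast enough with $k$, we deduce that $w_k\sim\kappa k^{-1/3}$ for odd $k$. This completes (ii).
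\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.tail}]
The order of the mean follows from \eqref{e.mean} and (A). The upper bound in \eqref{e.gps} follows from (i). Part (ii) gives the lower bound for $k\le\eps R^{3/4}$ with some small $\eps>0$, and monotonicity in $k$ extends it to $k\le R^{3/4}$. The two asymptotic formulas follow by summing (ii) over $k$, with (i) controlling the tail of the second sum.
\end{proof}

\section{Some open problems}

\begin{enumerate}
\item Find the order of $W_k$ at even levels $k\ll R^{3/4}$. We have shown only that it is $o(k^{-1/3}R^{-1/2})$.
\item Prove an analog of Theorem~\ref{t.main} for bond percolation on $\mathbb Z^2$. There, reversing the bits is not by itself a symmetry of the four-arm event, so we expect no parity effect.
\item Are $\varrho_0$ and $\varrho_1$ positive on all of $(0,\infty)$, and how fast do they decay at infinity?
\end{enumerate}

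\end{document}
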